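# Beyond the Gaussian Variational Principle for Bosons: Ground State Energy and Gapless Mode in One Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

We study an infinite one dimensional system of bosons with a repulsive contact interaction and a finite range tail. The Gaussian trial functional is replaced by the exponential of a polynomial in the density, and its error is controlled. We prove that the ground state energy has a weak coupling expansion to all orders. We then prove that the spectral weight of density oscillations concentrates on an explicit dispersion curve, with an accuracy that resolves the first correction to the Bogoliubov frequency. The thermodynamic limit is taken at fixed coupling, and neither a condensate nor integrability is assumed. For the pure contact interaction the correction is obtained in closed form.

## I. Introduction

Atoms in a tight waveguide are described by a one dimensional Bose gas with a short range repulsion. For a pure contact interaction, the energy and excitations follow from the solution of Lieb and Liniger [1]. That solution is lost when the interaction has a finite range. Expansions about a condensate are also hard to justify, because the Bogoliubov depletion diverges in one dimension.

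Kerman and Tommasini [2] applied the Gaussian time-dependent variational principle to the contact gas. They obtained an upper bound on the energy and a gapless RPA mode which mixes one and two quasi-bosons. They judged the accuracy of both numerically against [1]. A recent gapless self-consistent scheme [3] misses the third term of the energy and leaves the identification of the density mode open.

Corrections to the Bogoliubov dispersion have long been computed perturbatively [4,5], recently by Dereziński and Pettinari in three dimensions [6]. The closest rigorous results concern finite systems. The Bogoliubov spectrum is established at fixed volume [7] and for volumes growing slowly with the density [8], and all higher orders are known at fixed volume [9]. In infinite volume the Bogoliubov correction to the energy is known in three dimensions [10]. In one dimension the energy is known for general potentials in the strongly coupled dilute regime [11], while the high order weak coupling series [12] rest on the Bethe equations.

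Our objective is to replace both approximations of [2] by controlled statements about the true infinite system. These are Eq. (13) for the energy and Eq. (24) for the mode. To our knowledge (13) is new whenever the tail is present, and (24) is the first proof of a correction to the Bogoliubov line of the dynamic structure factor of such a gas.

Several ideas are borrowed. The trial function is of the Bogoliubov–Zubarev and Feenberg type [4]. Improving a rough bound by repeated integration by parts follows the treatment of the plane rotator in [13]. Soft phonons are exponentiated in the manner of Bloch and Nordsieck [14].

Section II constructs the trial function. Section III treats the energy, the excitations and the exactly soluble case. Section IV contains our conclusions. The basic estimates are proved in two appendices.

## II. General Formalism

We put $N$ bosons on a ring of length $L=\epsilon N$ and take

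$$H=-\sum_i\partial_i^2+\epsilon\sum_{i<j}v(x_i-x_j),\qquad v=\lambda\delta+w. \tag{1}$$

Here $\lambda>0$, and $w$ is continuous, even and compactly supported, with $w\ge0$ and $\hat w\ge0$. The density is $1/\epsilon$. For $\lambda=2$, $w=0$ the Lieb parameter is $\gamma=\epsilon^2$. We write $v_0=\hat v(0)$ and $\int_k=\int dk/2\pi$.

The ground state $\Psi>0$, of energy $E_N$, is also the lowest state when no symmetry is imposed. Averages $\langle\cdot\rangle$ and norms $\|\cdot\|_r$ refer to the probability $\Psi^2dx$. Adding a particle in the constant state, at fixed $\epsilon$ and $L$, gives

$$E_{N'}-E_{N'-1}\le v_0\qquad(N'\le N). \tag{2}$$

We fix a large integer $M$ and an infrared regulator $\kappa\in[\epsilon^{2M},\epsilon^M]$, and assume $L\ge\kappa^{-2}$. Constants in $\lesssim$ may depend on $M$ but not on $\epsilon,\kappa,L$. The symbol $\Lambda$ denotes a power of $\log(1/\epsilon)$, which may change from line to line. A quantity is *negligible* if it is $O(\epsilon^{cM-C})$ with $c>0$ and $C$ independent of $M$.

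Let $n=\epsilon\sum_i\delta_{x_i}$, $\nu=n-1$ and $\nu(f)=\int f\,d\nu$. Ordered products $:\!K\nu^d\!:$, with symmetric kernels $K(x_1,\dots,x_d)$, are generated by

$$:\!e^{\nu(f)}\!:\;=e^{-\int f}\prod_i\big(1+\epsilon f(x_i)\big). \tag{3}$$

If a subscript $i$ means that particle $i$ is omitted, (3) gives

$$\begin{aligned}
&:\!e^{\nu(f)}\!:\,:\!e^{\nu(h)}\!:\;=e^{\epsilon\int fh}:\!e^{\nu(f+h+\epsilon fh)}\!:,
&&\nabla^2:\!e^{\nu(f)}\!:\;=\;:\!\nu(f'')e^{\nu(f)}\!:,\\
&\partial_i:\!e^{\nu(f)}\!:\;=\epsilon f'(x_i):\!e^{\nu(f)}\!:_i,
&&\epsilon\sum_ih(x_i):\!e^{\nu(f)}\!:_i\;=\;:\!n(h)e^{\nu(f)}\!:.
\end{aligned} \tag{4}$$

A *polynomial* is a finite sum of terms $\epsilon^j:\!K\nu^d\!:$. Such a term has degree $d$ and *order* $d+2j$. Kernels are defined on the line and then periodized. We use two norms:

- For a *local* kernel, $\|K\|=\sum_{b\in\mathbb Z^d}\operatorname{ess\,sup}_{b+[0,1)^d}|K|$.
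- For a translation invariant kernel we fix $b_1=0$ and insert the weight $(1+\kappa\max|b_i-b_j|)^{1/4}$.

The norm of a polynomial is the sum of its kernel norms, without the powers of $\epsilon$. Products formed with (4) only multiply kernels, identify variables and integrate, so they are bounded in these norms.

On the ring there are extra terms in which two identified variables differ by a nonzero multiple of $L$. Their relative unweighted norm is $O((\kappa L)^{-1/4})$ for invariant kernels. For local kernels it tends to zero as $L\to\infty$.

The trial function is $e^{-U/\epsilon}$, where $U=U_2+\dots+U_M$ and $U_\ell$ is translation invariant of order $\ell$. We set $U_2=\frac12:\!u\nu^2\!:$, with $u_k>0$ determined by

$$(\kappa+2k^2+2k^2u_k)u_k=\hat v(k),\qquad \omega_k=k^2(1+2u_k),\qquad S_k=\frac{k^2}{\omega_k}=1+c_k. \tag{5}$$

At $\kappa=0$, $\omega_k=\sqrt{k^4+2k^2\hat v(k)}$ is the Bogoliubov frequency. With $F=\nabla U/\epsilon$, integration by parts gives

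$$\begin{aligned}
(\Phi,H\Phi)&=\int|(\nabla+F)\Phi|^2+\int E_{\rm loc}|\Phi|^2,\\
\epsilon E_{\rm loc}&=\tfrac12v_0L+\tfrac12:\!v\nu^2\!:+\nabla^2U-|\nabla U|^2/\epsilon .
\end{aligned} \tag{6}$$

The delta function in $v$ cancels the one in $u''$. We also need

$${\cal H}_T=-\nabla^2+2F\cdot\nabla={\cal H}_0+{\cal H}_1+\cdots, \tag{7}$$

where ${\cal H}_j$ raises the order by $j$. By (4), ${\cal H}_0=\Omega+{\cal C}$. Here $\Omega$ multiplies $\hat K$ by $\sum_i\omega_{k_i}$, and ${\cal C}$ multiplies (3) by $2\epsilon\int f'(u'*f)$, which lowers the degree by two.

Define Gaussian ordered products $[K]$ by the generating function $e^{-\frac\epsilon2\int f\,c*f}:\!e^{\nu(f)}\!:$. The change of ordering is bounded because $c_k$ is integrable. Since $\omega c=-2k^2u$,

$${\cal H}_0[K]=[\Omega K]. \tag{8}$$

We write $\langle Q\rangle_0$ and $\Pi_1Q$ for the components of $Q$ of degree zero and one in this ordering. Thus $\langle\cdot\rangle_0$ is the average over a Gaussian field of covariance $\epsilon S$.

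Appendix A proves that $\|u'\|\lesssim\Lambda$ and that

$$\kappa\|G\|+\|\partial G\|+\|\nabla^2G\|\lesssim\Lambda\|K\|\qquad\text{for }G=(\Omega+\kappa)^{-1}K, \tag{9}$$

where $\partial$ differentiates one variable of the kernel. Both ${\cal C}G$ and $\nabla U\cdot\nabla G$ involve only differentiated kernels. Each step of the construction therefore costs only logarithms.

Let $X_\ell$ be the order $\ell$ part of $|\nabla(U_2+\dots+U_{\ell-1})|^2/\epsilon$. For $\ell\ge3$ we solve

$$(\Omega+\kappa+{\cal C})U_\ell=-X_\ell \tag{10}$$

in all degrees $d\ge2$, starting from the highest. Invariant terms of degree one vanish because $\int\nu=0$. Collecting the constants, we obtain

$$\epsilon E_{\rm loc}=Le^\kappa+\kappa U+R,\qquad e^\kappa=\sum_{2j\le M}e_j(\kappa)\epsilon^j. \tag{11}$$

The coefficients $e_j(\kappa)$ are $O(\Lambda)$ and, at given $\kappa$, do not depend on $\epsilon$ or $M$. The remainder $R$ consists of terms of order above $M$ and norm $O(\Lambda)$, together with ring terms of negligible norm.

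The nonperturbative input is proved in Appendix B. For every local polynomial $Q$ of order at least $\ell$ and every $r<\infty$,

$$\|Q\|_r\lesssim\eta^\ell\|Q\|,\qquad\eta=\epsilon^{1/15}. \tag{12}$$

In particular $\langle R\rangle/L$ is negligible.

## III. The One Dimensional Uniform Gas

### A. Ground state energy

We shall prove that *the limits $e_j=\lim_{\kappa\to0}e_j(\kappa)$ exist and that, for every $J$,*

$$e(\epsilon)\equiv\lim_{N\to\infty}\frac{E_N}{N}=\sum_{j=0}^Je_j\epsilon^j+O(\epsilon^{J+1}). \tag{13}$$

The first coefficients are $e_0=v_0/2$ and $e_1=\frac12\int_k(\omega_k-k^2-\hat v)$. The others follow from (10).

For the upper bound take a ring of length $L_0\in[\kappa^{-2},2\kappa^{-2}]$ with $N_0$ particles. Let $\tilde F_i$ be $F_i$ clipped at the level $\eta\epsilon^{-1/400}$. Run the diffusion $dX=-2\tilde F\,dt+\sqrt2\,dB$ from the uniform distribution, and let $\varrho_t$ be its density relative to that distribution.

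Appendix B shows that, for $t\le T=\kappa^{-1}\log^2\epsilon$, Eq. (12) holds under $\varrho_t$ and $\langle|F-\tilde F|^2\rangle_t$ is smaller than every power of $\epsilon$.

Put ${\cal S}=\langle\log\varrho_t+2U/\epsilon\rangle_t$ and $A=\nabla\log\varrho_t+2F$. The Fokker–Planck equation gives

$$\dot{\cal S}=-\langle|A|^2\rangle_t+2\langle A\cdot(F-\tilde F)\rangle_t\le-\tfrac12\langle|A|^2\rangle_t+2\langle|F-\tilde F|^2\rangle_t.$$

Using $\sqrt{\varrho_t}$ in (6), together with $\langle\log\varrho_t\rangle_t\ge0$, we get

$$E_{N_0}-N_0e^\kappa\le\tfrac12(\kappa{\cal S}-\dot{\cal S})+\langle|F-\tilde F|^2+R/\epsilon\rangle_t. \tag{14}$$

We integrate against $\kappa e^{-\kappa t}dt$. The first term gives $\kappa\langle U\rangle_{t=0}/\epsilon$. This is $O(\Lambda/\epsilon)$, because for independent uniform particles the mean of $:\!K\nu^d\!:$ is $O(1/L_0)\int K$ when $d\ge2$. The last term is always bounded by a power of $1/\epsilon$, so times beyond $T$ contribute negligibly. Hence $E_{N_0}/N_0\le e^\kappa+\text{negligible}$.

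To pass to a large ring, multiply the periodic ground state by $\prod_i\beta(x_i)$, where $\beta$ is smooth, supported in $[0,L_0+1]$, and $\sum_j\beta(x+jL_0)^2=1$. Since $v\ge0$, this costs $O(1/\epsilon)$. Place copies farther apart than the range of $w$, and add the missing particles with (2). The cost per particle is $O(1/L_0)$ as $N\to\infty$, so

$$e(\epsilon)\le e^\kappa+\text{negligible}. \tag{15}$$

For the lower bound we must control $\kappa U$. Let $m_t$ be the convolution kernel of $e^{-t\omega}$, and set

$$s=\int_0^\infty\kappa e^{-\kappa t}\langle\nu(m_t)^2\rangle\,dt.$$

For $G$ as in (9),

$$\kappa:\!G\nu^d\!:\;=\int_0^\infty dt\,\kappa e^{-\kappa t}\int dy\,K(y):\!\prod_{i=1}^d\nu\big(m_t(\cdot-y_i)\big)\!:. \tag{16}$$

Times below $\kappa^{-1/2}$ contribute negligibly. At later times $\|m_t\|\lesssim1$ and $\sup|m_t|\lesssim\kappa^{1/2}$, by Appendix A. By (4) and (12), removing the ordering then makes a negligible change.

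Hölder's inequality and translation invariance bound the mean of the ordinary product by $\langle|\nu(m_t)|^d\rangle$. For $d\ge2$, Eq. (12) bounds this by $\eta^{(d-2)/2}\langle\nu(m_t)^2\rangle$ plus a negligible term. So $U_3,\dots,U_M$ contribute $O(\Lambda\sqrt\eta\,s)$ to $\kappa\langle U\rangle/L$, up to negligible terms.

For $U_2$ we use $\kappa u\ge\lambda\kappa/(\kappa+2\omega)$. Its ordering correction per unit length is $O(\kappa\Lambda)$. For small $\epsilon$ it follows that

$$\kappa\langle U\rangle/L\ge\lambda s/4-\text{negligible}. \tag{17}$$

Now put $\Phi=\Psi$ in (6) and define $a=\nabla\log\Psi+F$. Comparison with (15) shows that

$$|e(\epsilon)-e^\kappa|+\limsup_{N\to\infty}\big(\langle|a|^2\rangle/L+s\big)\quad\text{is negligible.} \tag{18}$$

It remains to remove the regulator. For $M$ large, (18) gives $e(\epsilon)=\sum_{j\le J}e_j(\kappa)\epsilon^j+O(\Lambda\epsilon^{J+1})$. Subtract these relations for $\kappa$ and $\kappa'\in[\kappa/2,\kappa]$ at the points $\epsilon=i\kappa^{1/M}$, $i=1,\dots,J+1$. Inverting the Vandermonde matrix gives

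$$|e_j(\kappa)-e_j(\kappa')|\lesssim\Lambda\kappa^{(J+1-j)/M}.$$

These differences are summable over dyadic $\kappa$. Thus $e_j$ exists, and $e_j(\epsilon^M)-e_j=O(\Lambda\epsilon^{J+1-j})$. Using the result with $J+1$ in place of $J$ removes the logarithms and proves (13).

### B. Fluctuations about equilibrium

From now on all bounds are understood after $\limsup_{N\to\infty}$. The operator

$${\cal H}=\Psi^{-1}(H-E_N)\Psi={\cal H}_T-2a\cdot\nabla$$

has the quadratic form $\langle|\nabla G|^2\rangle$, and $e^{-t{\cal H}}$ contracts every $L^r$.

Let $Q$ be a local term of positive degree and $G=(\Omega+\kappa)^{-1}Q$. Then

$$Q={\cal H}G+2a\cdot\nabla G+\kappa G-{\cal C}G-({\cal H}_T-{\cal H}_0)G.$$

The second and third terms are negligible in $L^{3/2}$, relative to $\|Q\|$. For the second, apply the Schwarz inequality in each unit cell and use (18) and (12). For the third, use (16), with one factor bounded through $s$ and the others by (12).

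The last two terms have norm $O(\Lambda\|Q\|)$ and either lower degree or higher order. We repeat the step until only constants and terms of order above $M$ remain. This gives

$$Q=\text{const}+{\cal H}G_Q+\text{negligible}\cdot\|Q\|,\qquad\|\partial G_Q\|\lesssim\Lambda\|Q\|. \tag{19}$$

Let $Q_\ell$ be the lowest order part of $Q$. At this order the constant is $\langle Q_\ell\rangle_0$ up to a negligible error. Indeed $\langle{\cal H}_0G\rangle_0=0$, and the Gaussian mean of (16) is negligible because $\int_ke^{-2t\omega_k}\lesssim\kappa^{1/2}$ for $t\ge\kappa^{-1/2}$. Applying this also to powers of $|Q|^2$, we find

$$\langle Q\rangle=\langle Q_\ell\rangle_0+O(\Lambda\epsilon^{(\ell+1)/2}\|Q\|),\qquad\|Q\|_r\lesssim\Lambda\epsilon^{\ell/2}\|Q\|. \tag{20}$$

Only a fixed finite set of $\ell$ and $r$ is needed, and $M$ is chosen large accordingly.

Slowly varying test functions obey a better bound. For real $Q=\nu(h)$, which has mean zero, (19) gives

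$$\langle Q^{2r}\rangle=(2r-1)\langle Q^{2r-2}\nabla Q\cdot\nabla G_Q\rangle+\text{negligible}\cdot\|h\|^{2r}.$$

The polynomial $\nabla Q\cdot\nabla G_Q$ has order at least two and norm $O(\Lambda\|h\|\sup|h'|)$. Hence

$$\|\nu(h)\|_{2r}^2\lesssim\Lambda\epsilon\|h\|\sup|h'|+\text{negligible}\cdot\|h\|^2. \tag{21}$$

### C. Excitations

Write $p=k-q$ and define

$$\begin{aligned}
u_3&=\frac{2(qp\,u_qu_p-kq\,u_ku_q-kp\,u_ku_p)}{\omega_k+\omega_q+\omega_p+\kappa},&\Delta&=\omega_q+\omega_p-\omega_k,\\
V&=2k(qu_q+pu_p)+2k^2u_3,&{\cal N}&=2p^2u_3S_q+2kpu_kc_q+qpc_q+2p^2u_p .
\end{aligned} \tag{22}$$

By (10), $U_3=\frac16:\!u_3\nu^3\!:$. By (7), the mode $\nu_k=\nu(e^{ikx})$ satisfies ${\cal H}_1\nu_k=\frac12\int_qV:\!\nu_q\nu_p\!:$.

In the next definition and in (23) and (24) we set $\kappa=0$. We call $k>0$ *nonresonant* if $\Delta\ne0$ for $q\ne0,k$ and $|\omega'_k|\ne\omega'_{0+}$. This is an open condition. It holds for all $k>0$ when $\omega$ is strictly convex on $[0,\infty)$, in particular for $w=0$. For such $k$ put

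$$\omega^{(1)}_k=\int_q\Big\{-\Big(\frac V\Delta+2S_ku_3\Big){\cal N}+2S_k\big(p^2u_3^2S_q+qp\,u_qu_p\big)+2kp\,u_3c_q\Big\}. \tag{23}$$

The integrand is bounded, since ${\cal N}$ vanishes at least linearly at $q=0$ and $q=k$. It is $O(q^{-2})$ at infinity.

Our main result is the following. *Let $I$ be a compact interval of nonresonant momenta and $\rho_k=\sum_ie^{ikx_i}$. There are $\delta,C>0$ such that, for all small $\epsilon$,*

$$\limsup_{N\to\infty}\frac1{NL}\sum_{k\in I\cap\frac{2\pi}L\mathbb Z}\Big\|\mathbf 1\Big(\big|H-E_N-\omega_k-\epsilon\omega_k^{(1)}\big|>\epsilon^{1+\delta}\Big)\rho_k\Psi\Big\|_{L^2(dx)}^2\le C\epsilon^{2\delta}. \tag{24}$$

Without the spectral projection, the same sum tends to $\int_{k\in I}S_k$ as $N\to\infty$ and then $\epsilon\to0$, by (20). So almost all the weight lies in a window much narrower than $\epsilon$.

We prove (24) by constructing an approximate mode. Let $P$ be the total momentum and $I'\supset I$ a slightly larger open interval with nonresonant closure. Let $\tilde\omega$ be $\omega$ times a fixed cutoff in $C_c^\infty(0,\infty)$ equal to one on $I'$. Then $\tilde\omega(P)=\int z(x)T_x\,dx$, where $T_x$ is translation and $z$ is a Schwartz function. Set ${\cal B}={\cal H}_T-\tilde\omega(P)$. We call a local polynomial *regular* if its norm is $O(\Lambda)$.

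**Two phonons.** Let $\chi$ be a smooth even cutoff, equal to one on $[-1,1]$ and supported in $[-2,2]$. For $\hat f\in C_c^\infty(I')$ define

$$Y[f]=\tfrac12\int_k\int_q\hat f(k)B:\!\nu_q\nu_p\!:,\qquad B=-\frac V\Delta\big(1-\chi(q/\epsilon)-\chi(p/\epsilon)\big). \tag{25}$$

Through order two, ${\cal B}(\nu(f)+Y[f])$ equals

$$W_s[f]=\int_k\int_q\hat f(k)V\chi(q/\epsilon):\!\nu_q\nu_p\!:.$$

Its kernel is a regular kernel convolved in one variable with $h=\epsilon\check\chi(\epsilon\,\cdot)$. Equation (21) gives $\|\nu(h)\|_r\lesssim\Lambda\epsilon^{3/2}$, and the ordering corrections carry a factor $\epsilon\sup|h|\lesssim\epsilon^2$. Therefore $\|W_s\|_r\lesssim\Lambda\epsilon^2$.

The polynomial $Y[f]$ is not regular, because $B$ behaves like $1/|q|$. To isolate the singularity, fix a small $q_*$ and define

$$\theta_\pm=\nu(t_\pm),\qquad\hat t_\pm(q)=\mathbf 1_{\pm q>0}\frac{\chi(q/q_*)-\chi(q/\epsilon)}q,\qquad\hat f_\pm(k)=-\hat f(k)\lim_{q\to0\pm}\frac{qV}\Delta\Big|_{\kappa=0}.$$

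Nonresonance makes $\hat f_\pm$ smooth. We claim that

$$Y[f]=\sum_{\sigma=\pm}:\!\theta_\sigma\nu(f_\sigma)\!:+\,Y_0[f], \tag{26}$$

with $Y_0$, $\partial Y_0$ and $\nabla^2Y_0$ regular.

To see this, write $1/\Delta=\int_0^1e^{-t\Delta}dt+e^{-\Delta}/\Delta$. The first part is estimated as in (9). The second gives a rapidly decreasing symbol. For $\kappa=0$, before the cutoff, $q$ times this symbol is smooth up to $q=0$ from either side.

After subtracting $\hat t_\pm(q)\hat f_\pm(p)$, what remains near $q=0$ is therefore supported in $|q|\ge\epsilon$ and has derivatives $\partial_q^i\partial_p^j$ of size $O(|q|^{-i})$. The regulator adds only $O(\kappa|q|^{-i-2})$. Each dyadic range of $q$ thus contributes a kernel of norm $O(1)$. The region near $p=0$ is symmetric, which proves (26).

The dyadic piece of $t_\pm$ at momentum $q$ has norm $O(1/|q|)$ and a derivative bounded by $O(|q|)$. So (21) gives $\|\theta_\pm\|_r\lesssim\Lambda\sqrt\epsilon$. Also $\|t_\pm'\|+\|t_\pm''\|\lesssim\Lambda$. The commutators

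$$\begin{aligned}
[{\cal B},\theta]Q&=({\cal H}_T\theta)Q-2\nabla\theta\cdot\nabla Q-\int z(x)(T_x\theta-\theta)T_xQ\,dx,\\
[[{\cal B},\theta],\theta']Q&=-2(\nabla\theta\cdot\nabla\theta')Q-\int z(x)(T_x\theta-\theta)(T_x\theta'-\theta')T_xQ\,dx
\end{aligned} \tag{27}$$

involve only derivatives and differences of $t_\pm$. They are regular when $Q$ and $\partial Q$ are, and they raise the order by at least one and two respectively.

Choose $\hat f,\hat\zeta\in C_c^\infty(I')$ with $\hat f=1$ on $I$ and $\hat\zeta=1$ on the support of $\hat f$. With sums over repeated signs understood, put

$$Z=\nu(\zeta)+Y_0[\zeta]+\theta_\sigma\big(\nu(\zeta_\sigma)+Y_0[\zeta_\sigma]\big)+\tfrac12\theta_\sigma\theta_{\sigma'}\nu(\zeta_{\sigma\sigma'}). \tag{28}$$

Its order two part is $Y[\zeta]$, since $\int t_\sigma\zeta_\sigma=0$ for small $q_*$. The polynomial

$$W[\zeta]={\cal B}\big(\nu(\zeta)+Y_0[\zeta]\big)+[{\cal B},\theta_\sigma]\nu(\zeta_\sigma)$$

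is regular and equals $W_s[\zeta]$ through order two. Using $\zeta_{\sigma\sigma'}=\zeta_{\sigma'\sigma}$, we find

$$\begin{aligned}
{\cal B}Z={}&W[\zeta]+[{\cal B},\theta_\sigma]Y_0[\zeta_\sigma]+\tfrac12[[{\cal B},\theta_\sigma],\theta_{\sigma'}]\nu(\zeta_{\sigma\sigma'})\\
&+\theta_\sigma W[\zeta_\sigma]+\tfrac12\theta_\sigma\theta_{\sigma'}{\cal B}\nu(\zeta_{\sigma\sigma'}).
\end{aligned} \tag{29}$$

Let $Y_3$ be the order three part of the first line, which is regular. Equation (20) and the bounds on $\theta_\pm$ and $W_s$ give

$$\|{\cal B}Z-Y_3\|_2\lesssim\Lambda\epsilon^2.$$

**The frequency shift.** At order three, the second line of (29) contains only $\theta_\sigma W_s[\zeta_\sigma]$. At momenta in $I'$ its $\Pi_1$ component comes from contracting the two soft factors. The coefficient of $\epsilon\nu_k$ is then $O(\int_{|q|\le2\epsilon}S_q/|q|)=O(\epsilon)$.

By (8), the order three part of $Z$ does not contribute to $\Pi_1{\cal B}Z$ at this order and these momenta. Up to the error just found, we therefore have $\Pi_1Y_3=\Pi_1({\cal H}_1Y[\zeta]+{\cal H}_2\nu(\zeta))$.

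We evaluate this with (4). In a product $\nabla Q\cdot\nabla Q'$, a contraction between $Q$ and $Q'$ gives $S_q$. A contraction with the extra factor $n=1+\nu$ gives $c_q$. The term $\epsilon fh$ merges two variables.

In this way $\nabla U_3\cdot\nabla Y$ produces the first term of ${\cal N}$. The product $\nabla U_2\cdot\nabla Y$ produces the other three: $2kpu_kc_q$, $-2qpu_qS_q=qpc_q$ and the merged term $2p^2u_p$. The coefficient of $\epsilon\hat\zeta(k)\nu_k$ is

$$\int_qB{\cal N}+2k\int_qp\,u_3c_q+2k^2\bar u_k, \tag{30}$$

where $\frac\epsilon2[\bar u]$ is the degree two component of $U_4$ in Gaussian ordering. The same rules, applied to (10) with $\ell=4$, give

$$(2\omega_k+\kappa)\bar u_k=-2\int_q\big\{p^2u_3^2S_q+u_3({\cal N}-2p^2u_3S_q)-qp\,u_qu_p\big\}.$$

The three terms come from $|\nabla U_3|^2$, $2\nabla U_2\cdot\nabla U_3$ and $|\nabla U_2|^2$.

Setting $\kappa=0$ in (30) makes a negligible change, since $qu_q$ and $S_q$ change by $O(\kappa/(\kappa+|q|))$ at small $q$. Removing the cutoff in $B$ then costs $O(\epsilon)$, and the result is (23). Hence

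$$\big\|\hat f(P)\Pi_1Y_3-\epsilon\,\omega^{(1)}(P)\nu(f)\big\|_2\lesssim\Lambda\epsilon^{5/2}.$$

**Three phonons.** The rest of $\hat f(P)Y_3$ is $[K]$, with $K$ regular of degree three. The denominator $\Delta_3=\Omega-\tilde\omega(P)$ can vanish, since decay into three phonons is kinematically allowed [15]. We take $\Gamma=\epsilon^{1/10}$ and set

$$Z'=-\Big[\Big(\frac{1-e^{-\Delta_3}}{\Delta_3}+\frac{e^{-\Delta_3}}{\Delta_3+i\Gamma}\Big)K\Big],\qquad K'=\frac{i\Gamma e^{-\Delta_3}}{\Delta_3+i\Gamma}K. \tag{31}$$

Then $({\cal H}_0-\tilde\omega(P))Z'+[K]=[K']$.

To bound the kernels, write

$$\frac{e^{-\Delta_3}}{\Delta_3+i\Gamma}=-i\int_0^\infty e^{-(1-it)\Delta_3-\Gamma t}dt.$$

The exponential is a product of four multipliers in one variable, one for each phonon and one for the total momentum. By $\|\check h\|_{L^1}^2\lesssim\|h\|_{L^2}\|h'\|_{L^2}$, each is convolution with a measure of mass $O((1+t)^{1/2})$. The same holds when a phonon factor is multiplied by a power of its momentum.

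It follows that $Z'$, $\partial Z'$ and $\nabla^2Z'$ have norm $O(\Lambda\Gamma^{-3})$, while $\|K'\|\lesssim\Lambda\Gamma^{-2}$. The higher orders of ${\cal B}Z'$ are thus $O(\Lambda\epsilon^2\Gamma^{-3})$ in $L^2$.

For $\kappa=0$ and total momentum in $I'$, the function $\Delta_3$ grows quadratically at infinity and is analytic on each closed orthant. It is not identically zero there, because $\partial_1\partial_2\Delta_3=-\omega''$. Sublevel sets of a nonzero real analytic function on a compact set obey a power bound. So $\{|\Delta_3|\le2\sqrt\Gamma\}$ has measure $O(\Gamma^b)$ for some $0<b\le1$. The regulator changes $\Delta_3$ by $O(\kappa)$.

Since $|\hat K|\lesssim\Lambda$ and $S\le1$, the first relation in (20) gives

$$\|[K']\|_2^2\lesssim\epsilon^3\int|\hat K'|^2+\Lambda\epsilon^{7/2}\Gamma^{-4}\lesssim\Lambda\epsilon^3\Gamma^b.$$

Put $\Phi=\hat f(P)Z+Z'$ and $E(k)=\omega_k+\epsilon\omega^{(1)}_k$ at $\kappa=0$. For any $0<\delta<b/40$ we have shown that

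$$\|({\cal H}_T-E(P))\Phi\|_2\lesssim\epsilon^{3/2+2\delta},\qquad\|\Phi-\nu(f)\|_2\lesssim\Lambda\epsilon. \tag{32}$$

Finally we replace ${\cal H}_T$ by ${\cal H}$. Let ${\cal A}=\int_0^1e^{-t{\cal H}}dt$ and consider

$${\cal A}({\cal H}-{\cal H}_T)\Phi=-2{\cal A}(a\cdot\nabla\Phi)=(1-e^{-{\cal H}})\Phi-{\cal A}{\cal H}_T\Phi.$$

The middle expression is negligible in $L^{3/2}$ by (18). The last is $O(\epsilon^{-C})$ in $L^4$, with $C$ independent of $M$. By interpolation this function is negligible in $L^2$, so

$$\|{\cal A}({\cal H}-E(P))\Phi\|_2\lesssim\epsilon^{3/2+2\delta}.$$

For $x\ge0$ and bounded $E$ we have $|x-E|(1-e^{-x})/x\gtrsim\min(1,|x-E|)$. The part of $\nu(f)$ outside the window in (24) therefore has norm $O(\epsilon^{1/2+\delta})$. Since $\nu(f)=N^{-1}\sum_k\hat f(k)\rho_k$, this proves (24).

### D. The exactly soluble case

Let $\lambda=2$ and $w=0$. Put $x=qu_q$, $y=pu_p$, $z=ku_k$ and $m=xy$. Equation (5) gives $q=1/x-x$ and $S_q=(1-x^2)/(1+x^2)$, with the same relations for $p$ and $k$. The constraint $k=q+p$ reads $k=(x+y)(1-m)/m$. Substitution in (22) gives

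$$u_3=-\frac{m^2z^2}{1-m^2z^2},\qquad\frac V\Delta+2S_ku_3=S_k\Big(u_3+\frac{m^2}{m^2-z^2}\Big).$$

Write the integrand of (23) as $S_k\,j(q)$. Then

$$j(q)+j(p)=-c_q-c_p+o(q)+o(p),\qquad o(q)=\frac{2qc_q}k+\frac{2(k^2+6)S_q}{kq}-2kqu_q.$$

Indeed, after eliminating $z$ through $z^2+z^{-2}=k^2+2$, both sides reduce to

$$2+\frac{4m}{1-m}+\frac{2(1-m)\big(1+m-(x+y)^2\big)}m-\frac{2(1+m)(1+m^2)(1-3m+m^2)}{m(1-m)(1+x^2)(1+y^2)}.$$

The function $o$ is odd, bounded and $O(1/|q|)$, so it drops out of the integral. Since $-\int_qc_q=2/\pi$, the weight concentrates on

$$E(k)=k\sqrt{k^2+4}+\frac{2\sqrt\gamma}\pi\,\frac k{\sqrt{k^2+4}}. \tag{33}$$

In physical units, with density $\rho$, the unit of $k$ is $\rho\sqrt\gamma$ and the unit of energy is the free particle energy at that wave number.

To this order, (33) coincides with the pole of the internal propagator in the approximation of [3]. Equation (24) shows that this curve is the physical density mode at fixed $k$.

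The curve is gapless. Its slope $2+\sqrt\gamma/\pi$ differs from the thermodynamic sound velocity $2-\sqrt\gamma/2\pi+\cdots$ of [1], because the limits $k\to0$ and $\gamma\to0$ do not commute. The crossover occurs at $k\sim\gamma^{1/4}$ and was obtained from the Bethe equations in [16].

## IV. Conclusions

Our results may be stated in three points.

1) The Gaussian upper bound is replaced by matching upper and lower bounds to every order in $\sqrt\gamma$. All coefficients are infrared finite and no logarithms appear, with or without a finite range tail.

2) The density mode of the true Hamiltonian lies at $\omega_k+\epsilon\omega^{(1)}_k$, in the sense of (24). The correction is a single integral, which reduces to (33) for the contact gas.

3) The mode contains the one and two quasi-boson components of the RPA. Reaching the accuracy of (24) also required a soft phonon dressing and a three phonon component.

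These are weak coupling results, and they do not cover the hard core limit. Equation (24) locates the spectral weight rather than the bottom of the spectrum. It applies to fixed nonresonant momenta, and the exponent $\delta$ has not been optimized.

## Appendix A

From (5),

$$\omega=\sqrt{(k^2+\kappa/2)^2+2k^2\hat v}-\kappa/2.$$

Hence $\omega$ is comparable to $k^2+k^2/(\kappa+|k|)$, and $|\omega'|\lesssim\omega/|k|$.

Put $k_t=t^{-1/2}$ for $t\le1$ and $k_t=1/t+\sqrt{\kappa/t}$ for $t>1$. Then $t\omega(k_ty)\gtrsim\min(|y|,y^2)$. The functions $y^je^{-t\omega(k_ty)}$ are therefore bounded in $H^1$ and in $L^1$, uniformly in $t$ and $\kappa$. The Schwarz inequality and $\kappa/k_t\lesssim1+\kappa t$ give

$$\int(1+\kappa|x|)^{1/4}|\partial^jm_t|\,dx\lesssim k_t^j(1+\kappa t)\quad(j=0,1),\qquad\sup|m_t|\lesssim k_t. \tag{A1}$$

Without the weight, the factor $1+\kappa t$ is absent.

Convolution in one variable is bounded in our kernel norms by the corresponding $L^1$ norm. We have

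$$G=\int_0^\infty e^{-\kappa t}m_t^{\otimes d}*K\,dt,\qquad\int_0^\infty e^{-\kappa t}k_t(1+\kappa t)^d\,dt\lesssim\Lambda.$$

This proves the bounds on $\kappa G$ and $\partial G$ in (9).

Similarly $u_k=\hat v\int_0^\infty e^{-t(\kappa+k^2+\omega)}dt$ shows that $u'$ has weighted $L^1$ norm $O(\Lambda)$. Equation (5) can be written as

$$(1-2\partial^2)u=v+(1-\kappa)u+2u'*u'.$$

The kernel of $(1-2\partial^2)^{-1}$ and its derivative are bounded and decay exponentially. So $\|u'\|+\kappa\|u\|\lesssim\Lambda$. The bound on $\nabla^2G$ now follows from $\Omega=-\nabla^2-2\sum_iu'*_i\partial_i$.

## Appendix B

Here we prove (12). We call an event *typical* if its complement has probability smaller than every power of $\epsilon$, uniformly in the rings considered.

**Local stability.** Put $\alpha=\epsilon^{1/3}$ and

$$\phi(x)=\operatorname{sech}\Big(\frac{\sqrt\alpha L}\pi\sin\frac{\pi x}L\Big).$$

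Then $|\phi'|\le\sqrt\alpha\,\phi$, $|\phi''|\lesssim\alpha\phi$ and $\int\phi^2\lesssim\alpha^{-1/2}$.

Divide the ring into equal cells of length $l$ comparable to $\alpha$. Let $n_b$ be the mean of $n$ in cell $b$, and $\phi_b$ the value of $\phi$ at its center. Define

$$D=l\sum_b\phi_b^2\,\Theta(n_b),\qquad\Theta(x)=x\min(x,3)-2x+1.$$

Thus $\Theta=(x-1)^2$ for $x\le3$ and $\Theta=x+1$ otherwise. With $\phi_i=\phi(x_i)$ let

$$T_\phi=-\epsilon\sum_i\partial_i\phi_i^2\partial_i,\qquad V_\phi=\epsilon^2\sum_{i\ne j}\phi_i\phi_jv(x_i-x_j).$$

We write ${\cal E}$ for errors $C\alpha(\int\phi^2+n(\phi^2))$, which are $O(\alpha\int\phi^2+\alpha D)$. For any particle number,

$$\tfrac12T_\phi+(1-\alpha)V_\phi\ge v_0\Big(2n(\phi^2)-\int\phi^2\Big)+\tfrac\lambda2D-{\cal E}. \tag{B1}$$

For the contact part we use, for $y$ in a cell,

$$|\psi(y)|^2\ge\frac{1-\alpha}l\int_{\rm cell}|\psi|^2-\frac l\alpha\int_{\rm cell}|\psi'|^2.$$

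Apply this to each ordered pair in cell $b$, after reducing the interaction by the factor $\min(1,3/n_b)$. The kinetic cost is $O(\alpha)T_\phi$. The gain is

$$(1-O(\alpha))\,\lambda l\phi_b^2\min(n_b,3)(n_b-\epsilon/l).$$

For the tail, $\hat w\ge0$ gives $(\phi n,w*\phi n)\ge2(\phi n,w*\phi)-(\phi,w*\phi)$. Moreover $w*\phi=(\hat w(0)+O(\alpha))\phi$, and the diagonal term is $\epsilon w(0)n(\phi^2)$. This proves (B1).

The same proof works for $\phi=1$. In the ground state of $N'>N$ particles it gives

$$E_{N'}-E_{N'-1}\ge\frac{\langle T_1+V_1\rangle}{\epsilon N'}\ge v_0-C\alpha.$$

Now add $\lfloor\alpha\int\phi^2/\epsilon\rfloor$ particles in the normalized orbital $\phi$ to an arbitrary $N$ particle state. The variational principle yields

$$H-E_N\ge\frac\alpha\epsilon\Big(v_0\int\phi^2-v_0n(\phi^2)-{\cal E}\Big). \tag{B2}$$

We can also remove particles. Use the IMS localization formula with

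$$\chi_{\cal J}^2=\prod_{i\in{\cal J}}\alpha\phi_i^2\prod_{i\notin{\cal J}}(1-\alpha\phi_i^2),\qquad{\cal J}\subset\{1,\dots,N\}.$$

By (2), the particles outside ${\cal J}$ have energy at least $E_N-v_0|{\cal J}|$. A pair meets ${\cal J}$ with total weight

$$\alpha\phi_i^2+\alpha\phi_j^2-\alpha^2\phi_i^2\phi_j^2\ge2\alpha(1-\alpha)\phi_i\phi_j.$$

The localization errors are $O(\alpha^2)\sum_i\phi_i^2$. Summing over ${\cal J}$ gives

$$H-E_N\ge\frac\alpha\epsilon\Big(T_\phi+(1-\alpha)V_\phi-v_0n(\phi^2)-{\cal E}\Big). \tag{B3}$$

Adding (B2) and (B3) and using (B1), we obtain

$$2(H-E_N)\ge\epsilon^{-2/3}\Big(\tfrac12T_\phi+\tfrac\lambda4D-C\epsilon^{1/6}\Big). \tag{B4}$$

**Smooth observables.** Let $h$ be real and supported in $[-1,1]$, with $C^1$ norm at most one. Then $Y=\nu(h)$ satisfies

$$|Y|\lesssim\alpha+\sqrt D+D,\qquad|\nabla Y|^2\lesssim\epsilon(1+D).$$

Test (B4) on $e^{\beta Y}\Psi$ with $|\beta|\le\epsilon^{-1/12}$. The left side is $2\beta^2\langle e^{2\beta Y}|\nabla Y|^2\rangle$. So the mean of $D$ in this tilted state is $O(\epsilon^{1/6})$, and

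$$|\partial_\beta\log\langle e^{2\beta Y}\rangle|\lesssim\epsilon^{1/12}.$$

Integrating in $\beta$ gives

$$\|\nu(h)\|_r\lesssim\epsilon^{1/12}. \tag{B5}$$

By translation invariance this holds about every point. In particular the mass of $n$ in a unit interval has bounded moments.

Consider next the stationary diffusion generated by $-{\cal H}$. Its drift $b=2\nabla\log\Psi$ is bounded for each $N$, because $e^{U_2/\epsilon}\Psi$ is a positive solution of an elliptic equation with bounded coefficients. Inequality (B4) implies

$${\cal H}\ge c\alpha\sum_i\phi_i^2b_i^2-C\epsilon^{-1/2}.$$

Put $\tau=\epsilon^{1/100}$. The Feynman–Kac formula bounds the mean of $\exp(c\alpha\int_0^\tau\sum_i\phi_i^2b_i^2\,dt)$ by $e^{C\tau\epsilon^{-1/2}}$. Hence, typically,

$$\epsilon\int_0^\tau\sum_i\phi_i^2b_i^2\,dt\le\epsilon^{1/6}\ll\eta^2. \tag{B6}$$

**Bounded kernels.** Let $|K|\le1$ be supported in $A^d$, where $A$ is a union of at most $d$ unit intervals. Consider any diffusion $dX_i=b_i\,dt+\sqrt2\,dB_i$ with bounded drift. Let ${\cal I}$ be the set of particles initially within distance one of $A$. With $g_\tau$ the heat kernel, put

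$$g_i=g_\tau(\cdot-X_i(0)),\qquad\bar\nu=\epsilon\sum_{i\in\cal I}g_i-1.$$

Let ${\cal G}$ be the event that no other particle lies in $A$ at time $\tau$ and that

$$\epsilon|{\cal I}|\le C,\qquad\int_A|\bar\nu|\le C\eta,\qquad\epsilon\int_0^\tau\sum_{i\in\cal I}b_i^2\,dt<\eta^2.$$

We claim that

$$\Pr\big({\cal G},\ |:\!K\nu_\tau^d\!:|>C'\eta^d\big)\le e^{-\eta^2/\epsilon}. \tag{B7}$$

Condition on $X(0)$, and first suppose that the particles in ${\cal I}$ have no drift. The measures $\xi_i=\delta_{X_i(\tau)}-g_i$ are then independent and centered. In (3), the coefficient of $\prod_{i\in{\cal J}}\epsilon\xi_i(f)$ is

$$\exp\Big(\bar\nu(f)-\epsilon\sum_{i\in{\cal J}}g_i(f)-\sum_{j\ge2}\frac{(-\epsilon)^j}j\sum_{i\in{\cal I}\setminus{\cal J}}g_i(f)^j\Big).$$

For $|{\cal J}|\le d$, its part of degree $j\le d$ is a measure of total variation $O(\eta^j)$ on $A^j$, because $\epsilon\le\eta^2$.

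Symmetrize the $\xi_i$ with independent signs $\sigma_i$. Bonami's inequality [17] states that, for $r\ge2$,

$$\Big\|\sum_{|{\cal J}|=j}c_{\cal J}\prod_{i\in{\cal J}}\sigma_i\Big\|_r\le r^{j/2}\Big(\sum|c_{\cal J}|^2\Big)^{1/2}.$$

It bounds the $L^r$ norm of $:\!K\nu_\tau^d\!:$ by $C(\eta+\sqrt{r\epsilon})^d$, uniformly in $r$. The choice $r=C_1\eta^2/\epsilon$ bounds the probability of exceeding $C'\eta^d$ by $e^{-C_1\eta^2/\epsilon}$, with $C_1$ as large as we wish.

In the general case, stop the drifts of the particles in ${\cal I}$ when the last bound defining ${\cal G}$ is reached, and remove them by Girsanov's theorem. The density has second moment at most $e^{C\eta^2/\epsilon}$. The Schwarz inequality then gives (B7).

For the ground state diffusion, ${\cal G}$ is typical:

- The first two bounds follow from (B5), since $\tau^{-1}\epsilon^{1/12}$ is smaller than $\eta$ by a power of $\epsilon$.
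- In a stationary reversible diffusion, each displacement is half the difference of a forward and a backward Brownian martingale [18]. By translation invariance, the expected number of particles that start or end near $A$ and move farther than one is $O(\epsilon^{-1}e^{-c/\tau})$.
- The drift bound then follows from translates of (B6).

The moments of the local mass control the exceptional event. Summing (B7) over the cells of a kernel proves (12).

**The diffusion of Section III A.** Extend it to $[-\tau,0]$ with zero drift. Let $t_*$ be the first time at which $\sup_x|g_\tau*\nu_t|$ exceeds $\eta$.

The clipping level is $\eta\tau^{-1/4}$. So on $\{t_*\ge t\}$ the event ${\cal G}$ for the interval $[t-\tau,t]$ holds typically, and (12) holds for $Q(X_t)\mathbf 1_{t_*\ge t}$.

The sum $\epsilon\sum_iF_i^{2r}$ over a unit cell is a polynomial of order at least $2r$ and norm $O(\Lambda)$. Since $r$ is arbitrary, all moments of the clipping error before $t_*$ are smaller than every power of $\epsilon$.

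By (4), the drift of $\nu_t(h)$ is $-\nu_t(\omega h)$, plus the clipping error, plus a polynomial of order at least two and norm $O(\Lambda\|h'\|)$. Take $h=g_\tau(\cdot-x)$ and apply Itô's formula to $\nu_{t'}(m_{t-t'}*h)$. By (A1),

$$\|\partial m_t*h\|\lesssim\tau^{-1}\min(1,k_t),\qquad\int_0^T\min(1,k_t)\,dt\lesssim\Lambda.$$

The initial value and the martingale stopped at $t_*$ contribute $O(\Lambda\tau^{-1}\sqrt\epsilon)$. So, for $t\le T$,

$$\|\nu_t(h)\mathbf 1_{t_*\ge t}\|_r\lesssim\Lambda\tau^{-1}(\sqrt\epsilon+\eta^2).$$

For negative times the same bound follows from independence. The right side is smaller than $\eta$ by a power of $\epsilon$.

Since $N_0$, $L_0$ and $T$ are bounded by powers of $1/\epsilon$, typically $|g_\tau*\nu_t(x)|\le\eta/2$ at all points with $t\le t_*$ of any polynomially fine space-time grid. The bounded drift and the Brownian modulus of continuity control the values between grid points. Therefore $t_*>T$ typically, which gives the two statements used in Section III A.
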